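\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\CH}{\widehat{CH}}

\begin{document}
\title[Arithmetic standard conjectures for large Grassmannians]{The arithmetic standard conjectures\\ for large Grassmannians with arbitrary metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G40, 14M15, 22E70, 81V74}
\begin{abstract}
The hard Lefschetz and Hodge index conjectures of Gillet and Soul\'e are proved, in every codimension and for every ample hermitian line bundle, for the Grassmannian $G(m,n)$ over any ring of integers, provided that $n$ is large and $m/n$ stays away from $0$ and $1$. A convexity property reduces the problem to an inequality for the invariant metric. This inequality identifies the ground state of a two-body $\mathfrak{su}(2)$-invariant operator on an exterior power. It is established using sums of squares and a rearrangement inequality on the sphere.
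\end{abstract}
\maketitle

\section{Introduction}
This paper establishes the arithmetic standard conjectures for a family of Grassmannians of unbounded rank, with no restriction on the codimension or on the ample hermitian line bundle. The conjectures will be derived from a spectral property of multifold tensor products of $\mathfrak{su}(2)$ representations.

The conjectures were formulated by Gillet and Soul\'e in \cite{GS94}. Let $\mathcal X$ be a regular scheme, projective and flat of relative dimension $d$ over $\mathbb Z$, and let $\CH^p(\mathcal X)_{\mathbb R}$ be its real arithmetic Chow groups \cite{GS90,GS94}. A hermitian line bundle is called ample if the underlying bundle is ample, its curvature is positive, and the sections of its large powers are spanned by sections of supremum norm less than $1$. The last condition can be replaced by the positivity of the heights of all subvarieties \cite{Zh}. Let $\hL$ be the first arithmetic Chern class of such a bundle. For $2p\leq d+1$, the conjectures read as follows.
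\begin{enumerate}
\item[(HL)] The map $\hL^{d+1-2p}:\CH^p(\mathcal X)_{\mathbb R}\to\CH^{d+1-p}(\mathcal X)_{\mathbb R}$ is an isomorphism.
\item[(HI)] If $0\neq z\in\CH^p(\mathcal X)_{\mathbb R}$ and $\hL^{d+2-2p}z=0$, then $(-1)^p\,\widehat{\deg}(z^2\hL^{d+1-2p})>0$.
\end{enumerate}

For arithmetic surfaces, (HI) goes back to Faltings and Hriljac \cite{Fa,Hr}, and Moriwaki extended it to codimension one on all arithmetic varieties \cite{Mo}. Much less is available in higher codimension. K\"unnemann reduced the conjectures to the Arakelov Chow groups \cite{Ku}. K\"unnemann and Maillot then showed that they hold on cellular schemes once the metric is multiplied by a sufficiently small constant \cite{KM}. This rescaling adds a large positive term to the quadratic form, so that it does not decide the conjectures for a given ample bundle.

Grassmannians are a natural test case, because their arithmetic Schubert calculus is known from the work of Maillot and Tamvakis \cite{Ma,Ta}. Kresch and Tamvakis used it to prove (HL) and (HI) on $G(2,n)$ for the Pl\"ucker bundle with its invariant metric \cite{KT}. Their proof rests on estimates for Racah polynomials. The sharp estimate that they conjectured was later obtained by Caughman and Terada \cite{CT}. These results concern one metric and rank two. The following will be proved here.

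\begin{theorem}
For every $\delta\in(0,1/2]$ there is an $n_0$ with the following property. Let $n\geq n_0$ and $\delta n\leq m\leq(1-\delta)n$, let $K$ be any number field, and let $\cG$ be the Grassmannian of rank $m$ quotients of $\mathcal O_K^{\,n}$. Then \textup{(HL)} and \textup{(HI)} hold on $\cG$ for all $p$ and for every ample hermitian line bundle.
\end{theorem}

The theorem does not cover small or very unbalanced Grassmannians, and $n_0$ is not made explicit. The hypotheses on $m$ and $n$ enter only in Section 5.

The paper proceeds as follows. In Section 2, the conjectures are restated as the positivity of a function on primitive cohomology. In Section 3, this function is shown to be monotone and convex in the metric, which reduces the problem to the invariant metric. In Section 4, it is expressed through invariant operators on tensor products of $\mathfrak{su}(2)$ representations. These operators are estimated in Section 5, where the proof is completed. Some closing comments are made in Section 6.

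\section{The Arakelov Chow groups of the Grassmannian}
Let $G$ be the complex Grassmannian, of dimension $d=m(n-m)$, and let $A^p=H^{2p}(G,\mathbb R)$. Let $S$ and $Q$ be the universal subbundle and quotient bundle, with the metrics induced from $\mathbb C^n$. The bundle $\mathcal O(1)=\det Q$ then has a $U(n)$-invariant metric $\|\cdot\|$, with curvature $\omega$ and class $L\in A^1$. Put
\[
r=d+1-2p,\qquad P^p=\{\alpha\in A^p: L^r\alpha=0\}.
\]
We write $dd^c=\ii\,\partial\bar\partial$, where $\ii=\sqrt{-1}/2\pi$.

The manifold $\cG(\mathbb C)$ has one copy of $G$ for each embedding $\sigma:K\to\mathbb C$. For forms on $\cG(\mathbb C)$, the symbol $\int_G$ will include the average over $\sigma$. Set $\int_\cG=2[K:\mathbb Q]^{-1}\widehat{\deg}$. Let $\iota$ be the usual map from forms to arithmetic Chow groups. The class $\iota(\eta)$ has curvature $dd^c\eta$, and one has
\[
\iota(\eta)\,z=\iota(\eta\wedge\mathrm{curv}\,z),\qquad \int_\cG\iota(\eta)=\int_G\eta .
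\]

A \emph{potential} is a smooth real function $\phi$ on $\cG(\mathbb C)$, invariant under conjugation, such that $\omega_\phi=\omega+dd^c\phi>0$. The metric $\|\cdot\|e^{-\phi/2}$ on $\mathcal O(1)$ has the class $\hL_\phi=\hL_0+\iota(\phi)$. Since the class group of $K$ is finite, every ample hermitian line bundle has a power of the form $(\mathcal O(k),\|\cdot\|e^{-k\phi/2})$. We then say that $\phi$ is ample. It suffices to prove the conjectures for the classes $\hL_\phi$ with $\phi$ ample.

The Arakelov Chow group $CH^p_\phi\subset\CH^p(\cG)_{\mathbb R}$ consists of the classes whose curvature is harmonic for $\omega_\phi$. Multiplication by $\hL_\phi$ preserves these groups.

\begin{proposition}[\cite{Ku}]\label{Kunnemann}
If \textup{(HL)} and \textup{(HI)} hold for $\hL_\phi$ on all the groups $CH^p_\phi$, then they hold on all the groups $\CH^p(\cG)_{\mathbb R}$.
\end{proposition}

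There is an exact sequence
\[
0\longrightarrow A^{p-1}\stackrel{\iota}{\longrightarrow}CH^p_\phi\longrightarrow A^p\longrightarrow0 .
\]
Indeed, the Schubert cells give $CH^p(\cG)_{\mathbb R}=A^p$, and the kernel consists of the $\iota(\eta)$ with $\eta$ harmonic. By Dirichlet's unit theorem, $\iota(\eta)$ depends only on the average over $\sigma$ of the class of $\eta$. It determines this average by Poincar\'e duality.

For $0\neq\alpha\in P^p$ with a lift $\widehat\alpha\in CH^p_\phi$, define
\begin{equation}\label{q}
q_\phi(\alpha)=\frac{\int_\cG\widehat\alpha^{\,2}\,\hL_\phi^{\,r}}{r\int_G\alpha^2L^{r-1}} .
\end{equation}
This does not depend on the lift, since $L^r\alpha=0$. The denominator has the sign $(-1)^p$ by the Hodge--Riemann relations. The next criterion is of the kind used in \cite{KT,KM}.

\begin{lemma}\label{criterion}
If $q_\phi(\alpha)>0$ for all nonzero primitive classes $\alpha$, then \textup{(HL)} and \textup{(HI)} hold for $\hL_\phi$.
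\end{lemma}
\begin{proof}
Let $b_p=\dim A^p$, and consider the form $B_p(z,z')=(-1)^p\int_\cG zz'\hL_\phi^{\,r}$ on $CH^p_\phi$. The subspace $\iota(A^{p-1})$ is isotropic. By the classical hard Lefschetz theorem it meets the radical trivially. Its orthogonal is the preimage of $P^p$, and the form induced on $P^p$ is positive definite. Hence $B_p$ is nondegenerate, with signature $b_p-b_{p-1}$. Since $CH^p_\phi$ and $CH^{d+1-p}_\phi$ have the same dimension, (HL) follows for these groups.

One therefore has an orthogonal decomposition $CH^p_\phi=\ker\hL_\phi^{\,r+1}\oplus\hL_\phi CH^{p-1}_\phi$, and $B_p$ restricts to $-B_{p-1}$ on the second summand. The signature on the first summand is thus $b_p-b_{p-2}$, which is its dimension. This gives (HI), and Proposition \ref{Kunnemann} applies.
\end{proof}

\section{Variation of the metric}
We now examine how $q_\phi(\alpha)$ depends on $\phi$. Let $\alpha_\phi$ be the harmonic representative of $\alpha$ for $\omega_\phi$. It is primitive at every point, so that
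\[
\mu_\phi=\frac{\alpha_\phi^2\,\omega_\phi^{r-1}}{\int_G\alpha^2L^{r-1}}
\]
is a probability measure on each copy of $G$.

\begin{lemma}\label{convex}
Along a smooth path of potentials $\phi_t$, one has
\begin{equation}\label{first}
\frac{d}{dt}q_{\phi_t}(\alpha)=\int_G\dot\phi_t\,d\mu_{\phi_t}.
\end{equation}
Let $\tau$ be a complex variable. If the form $\Theta=\omega+dd^c\phi_{\tau+\bar\tau}$ is nonnegative on the product of $G$ with a strip in the $\tau$-plane, then $q_{\phi_t}(\alpha)$ is convex in $t$.
\end{lemma}
\begin{proof}
Write $\omega_t,\alpha_t$ for $\omega_{\phi_t},\alpha_{\phi_t}$, and $u=\dot\phi_t$. By the $dd^c$-lemma, the lifts can be taken to be $\widehat\alpha_0+\iota(\eta_t)$ with $\eta_t$ smooth in $t$. The derivative of the numerator of \eqref{q} is
\[
\int_G\big(2\dot\eta_t\,\alpha_t\,\omega_t^r+r\,u\,\alpha_t^2\,\omega_t^{r-1}\big).
\]
Since $\alpha_t\omega_t^r=0$, this proves \eqref{first}.

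For the convexity, one can add a small multiple of $t^2$ to $\phi_t$ and assume that $\Theta>0$. Differentiating $\alpha_t\omega_t^r=0$ gives
\begin{equation}\label{dot}
\dot\alpha_t\,\omega_t^r=-r\,\alpha_t\,\omega_t^{r-1}dd^cu,\qquad\dot\alpha_t\,\omega_t^{r+1}=0 .
\end{equation}
Let $\mathsf G$ be the Green operator of the $\partial$-Laplacian of $\omega_t$, and put $\beta=\ii^{-1}\partial^*\mathsf G\dot\alpha_t$. As $\dot\alpha_t$ is $dd^c$-exact, one has $\ii\partial\beta=\dot\alpha_t$, and $\beta=\bar\partial\xi$ for some form $\xi$. The commutator of $\partial^*$ with $\omega_t$ is a multiple of $\bar\partial$, so \eqref{dot} yields $\beta\,\omega_t^{r+1}=0$.

Put $\varepsilon=\ii\,d\tau\wedge d\bar\tau$. One has
\[
\Theta=\omega_t+\ii\,d\tau\wedge\bar\partial u+\ii\,\partial u\wedge d\bar\tau+\dot u\,\varepsilon .
\]
Consider the real $(p,p)$-form
\[
\widetilde\alpha=\alpha_t+\ii\,d\tau\wedge\beta+\ii\,\bar\beta\wedge d\bar\tau+\zeta\,\varepsilon .
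\]
The product $\widetilde\alpha\,\Theta^{r+1}$ is a multiple of $\varepsilon$. Multiplication by $\omega_t^{r+1}$ is bijective on $(p-1,p-1)$-forms, so $\zeta$ can be chosen to make this product vanish. Then $\widetilde\alpha$ is primitive for $\Theta$ in dimension $d+1$, whence $(-1)^p\widetilde\alpha^2\Theta^r\geq0$ pointwise.

The coefficient of $\varepsilon$ in $\widetilde\alpha^2\Theta^r$ is
\begin{multline*}
2\ii\beta\bar\beta\,\omega_t^r+2r\,\alpha_t\omega_t^{r-1}(\ii\beta\,\partial u+\ii\bar\partial u\,\bar\beta)\\
+r\dot u\,\alpha_t^2\omega_t^{r-1}+r(r-1)\,\alpha_t^2\omega_t^{r-2}\,\ii\bar\partial u\,\partial u .
\end{multline*}
Let $I=\int_Gu\,\dot\alpha_t\alpha_t\omega_t^{r-1}$. By Stokes' formula, the second term integrates to $4rI$. The first integrates to $2\int_G\xi\dot\alpha_t\omega_t^r$, which is $-2rI$ by \eqref{dot} and $dd^c\xi=\dot\alpha_t$. The total is therefore
\[
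2rI+r\int_G\dot u\,\alpha_t^2\omega_t^{r-1}+r(r-1)\int_Gu\,dd^cu\,\alpha_t^2\omega_t^{r-2}
=r\frac{d}{dt}\int_Gu\,\alpha_t^2\omega_t^{r-1}.
\]
Its product with $(-1)^p$ is nonnegative, so that \eqref{first} is nondecreasing in $t$.
\end{proof}

This lemma will be applied to Bergman geodesics, in the manner of Donaldson's lower bound for the Mabuchi energy \cite{Do}. Below, $q_0(1)$ is the value of \eqref{q} for $\phi=0$ and $\alpha=1\in P^0$.

\begin{proposition}\label{reduction}
If $\phi$ is ample, then $q_\phi(\alpha)>q_0(\alpha)-q_0(1)$ for every nonzero primitive class $\alpha$.
\end{proposition}
\begin{proof}
Taking products of small sections, one finds an $\epsilon>0$ such that, for all sufficiently divisible $k$, there are sections $s_1,\dots,s_D\in H^0(\cG,\mathcal O(k))$ which form a basis over $K$ and satisfy $\|s_i\|^2\leq e^{k(\phi-\epsilon)}$.

The form $\alpha_0$ is $U(n)$-invariant. Hence $\mu_0$ is the invariant probability measure, whatever the class $\alpha$. Let $M_\sigma$ be the Gram matrix of the $s_i$ in $L^2(\mu_0)$ at the embedding $\sigma$, and let $e^{\lambda_i}$ be its eigenvalues. There is an orthonormal basis $f_i$ with $\sum\|s_i\|^2=\sum e^{\lambda_i}\|f_i\|^2$. Define
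\[
\phi_t=\frac1k\log\Big(\frac1D\sum_ie^{t\lambda_i}\|f_i\|^2\Big).
\]
This path satisfies the hypothesis of Lemma \ref{convex}. One has $\phi_0=0$ by homogeneity, and $\phi_1\leq\phi-\epsilon$. Applying \eqref{first} on the segment from $\phi_1$ to $\phi$, and then convexity, gives
\[
q_\phi(\alpha)-\epsilon\geq q_{\phi_1}(\alpha)\geq q_0(\alpha)+\int_G\dot\phi_0\,d\mu_0
=q_0(\alpha)+\frac{\sum_\sigma\log\det M_\sigma}{[K:\mathbb Q]\,kD}.
\]
Let $M^{(k)}$ be the Gram matrix of a basis of the sections of $\mathcal O(k)$ over $\mathbb Z$. The determinant of the $s_i$ in this basis is a nonzero algebraic integer, so the last term is at least $(kD)^{-1}\log\det M^{(k)}$. By the arithmetic Hilbert--Samuel theorem \cite{AB}, this quantity tends to
\[
-\frac{\int_\cG\hL_0^{d+1}}{(d+1)\int_GL^d}=-q_0(1)
\]
as $k\to\infty$.
\end{proof}

It remains to prove that $q_0(\alpha)\geq q_0(1)$.

\section{The invariant metric and tensor products of $\mathfrak{su}(2)$ representations}
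Put $N=n-1$ and $V=\mathbb R[x]/(x^{N+1})$. Identify $A=\bigoplus A^p$ with $\Lambda^mV$ by
\begin{equation}\label{JT}
x^{a_1}\wedge\dots\wedge x^{a_m}\longleftrightarrow\det(\mathsf h_{a_i-m+j})_{1\leq i,j\leq m},
\end{equation}
where the $\mathsf h_k$ are the complete symmetric polynomials in the Chern roots of $Q$. Let $B$ be an operator on $V$, and let $Y$ be an operator on $V\otimes V$ commuting with the flip. They define the operators
\[
\rho(B)=\sum_iB^{(i)},\qquad\rho_2(Y)=\sum_{i<j}Y^{(ij)}
\]
on $\Lambda^mV$, where superscripts indicate tensor factors. Multiplication by the power sum $\mathsf p_\ell$ is $\rho(x^\ell)$. In particular $L=\rho(x)$.

We identify $V\otimes\mathbb C$ with the representation $\Sym^N=\Sym^N\mathbb C^2$ of $SU(2)$, in such a way that $x$ is the raising operator. In the orthonormal weight basis $|0\rangle,\dots,|N\rangle$, one has
\[
x|a-1\rangle=u_a|a\rangle,\qquad u_a=\sqrt{a(N+1-a)} .
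\]
Then $P^p$ consists of the lowest weight vectors of spin $d/2-p$. The class $1$ is proportional to $\psi_0=|0\rangle\wedge\dots\wedge|m-1\rangle$.

\subsection{The arithmetic Lefschetz operator}
Let $H_\ell=1+\frac12+\dots+\frac1\ell$. The Bott--Chern form of the universal sequence is given by the following formula.

\begin{proposition}[\cite{Ma,Ta}]
The total arithmetic Chern classes of $S$ and $Q$ satisfy
\[
\widehat c(S)\,\widehat c(Q)=1+\iota\Big(\sum_{\ell\geq1}(-1)^\ell H_\ell\,\mathsf p_\ell\Big).
\]
\end{proposition}

Since $S$ has rank $n-m$, it follows that $\widehat{\mathsf h}_k=\iota\big(\sum_\ell H_\ell\,\mathsf p_\ell\,\mathsf h_{k-1-\ell}\big)$ for $k>n-m$. Lift the basis \eqref{JT} to $CH_0$ by replacing $\mathsf h_k$ with $\widehat{\mathsf h}_k$, and denote the resulting linear map by $\beta\mapsto\widehat\beta$. Multiplication by $\hL_0=\widehat{\mathsf p}_1$ raises one exponent at a time. When an exponent reaches $N+1$, the preceding relation applies to the whole corresponding row of the determinant. This gives
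\[
\hL_0\,\widehat\beta=\widehat{L\beta}+\iota(U\beta),\qquad U=\sum_{\ell=1}^NH_\ell\,\rho(x^\ell)\rho(E_\ell),
\]
where $E_\ell$ maps $x^N$ to $x^{N-\ell}$ and the other monomials to $0$.

Let $\overline U$ be the average of $U$ under conjugation by $SU(2)$. The difference $U-\overline U$ has weight zero and no invariant component, so it equals $[L,B]$ for some $B$. For $\alpha,\alpha'\in P^p$, the contribution of this commutator telescopes to zero, and one finds
\[
\int_\cG\widehat\alpha'\,\widehat\alpha\,\hL_0^{\,r}=\sum_{i=0}^{r-1}\int_G\alpha'\,L^{r-1-i}UL^i\alpha=r\int_G\alpha'\,(\overline U\alpha)\,L^{r-1}.
\]
Hence $\overline U$ is symmetric for the Hodge--Riemann form on $P^p$, and $q_0(\alpha)$ is at least the least eigenvalue of $\overline U$ on $P^p$. Also $\overline U\psi_0=q_0(1)\psi_0$.

The space $\mathrm{End}(V)$ has one component of each spin $\ell=0,\dots,N$. Let $\Pi_\ell=\sum_kT_k\otimes T^k$, where $T_k$ and $T^k$ are bases of this component that are dual for the trace form. The operator $x^\ell$ has spin $\ell$, so the average of $x^\ell\otimes E_\ell$ is a multiple of $\Pi_\ell$. Since $\mathrm{tr}(x^\ell E_\ell)=1$, it equals $\Pi_\ell/(2\ell+1)$. Therefore
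\begin{equation}\label{Ubar}
\overline U=\mathrm{const}+2\sum_{\ell=1}^N\frac{H_\ell}{2\ell+1}\,\rho_2(\Pi_\ell).
\end{equation}

\begin{remark}
The eigenvalues of the $\Pi_\ell$ are proportional to $6j$-symbols. For $m=2$, formula \eqref{Ubar} thus produces sums of Racah polynomials weighted by harmonic numbers, as in \cite{KT}.
\end{remark}

\subsection{Partial exchange operators}
Regard $V$ as a subspace of $(\mathbb C^2)^{\otimes N}$. Let $X_j$ be the compression to $V\otimes V$ of the operator which exchanges $j$ of the $N$ factors between the two copies. Put $j'=N-j$. The operator $X_N$ is the flip and $X_{j'}=X_jX_N$, so that
\begin{equation}\label{flip}
X_{j'}=-X_j\quad\text{on }\Lambda^2V .
\end{equation}

An invariant operator on $V\otimes V$ is determined by its expectation in the unit vectors $e^{\otimes N}\otimes e'^{\otimes N}$. This expectation is a polynomial in $y=|\langle e,e'\rangle|^2$, which we call the symbol. The symbol of $X_j$ is $y^j$. By the addition theorem for spherical harmonics, that of $\Pi_\ell$ is a multiple of the Legendre polynomial $P_\ell(2y-1)$. As $\sum\Pi_\ell=X_N$, the multiple is $(2\ell+1)t_\ell$, where
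\[
t_\ell=\int_0^1y^NP_\ell(2y-1)\,dy=\frac{N!^2}{(N-\ell)!\,(N+\ell+1)!}.
\]
Expanding $P_\ell(2y-1)$ in powers of $y$, one obtains $\sum_\ell H_\ell\Pi_\ell/(2\ell+1)=\sum_jc_jX_j$ with
\[
c_j=\binom{2j}{j}t_j\sum_{i=0}^{j'}\frac{(-j')_i(2j+1)_i}{i!\,(N+j+2)_i}\,H_{j+i}.
\]
Dixon's summation formula \cite{AAR} gives
\[
\sum_{i=0}^{j'}\frac{(-j')_i(2j+1)_i(j+1+s)_i}{i!\,(N+j+2)_i(j+1-s)_i}=\frac{(2j+2)_{j'}(\frac12-s)_{j'}}{(j+\frac32)_{j'}(j+1-s)_{j'}} .
\]
Taking the value and the derivative at $s=0$, one finds
\[
c_j=\frac{N!^2}{(2N+1)!}\binom{2j}{j}\binom{2j'}{j'}\Big(\frac{H_N+H_j+H_{j'}}2-H_{2j'}\Big).
\]
Define $\Omega_j=-\rho_2(X_j)+\mathrm{const}$, with the constant chosen so that $\Omega_j\psi_0=0$. Note that $\Omega_0=0$. Combining the terms $j$ and $j'$ by means of \eqref{flip}, we arrive at the following statement.

\begin{proposition}\label{formula}
For $0\neq\alpha\in P^p$, the difference $q_0(\alpha)-q_0(1)$ is at least the least eigenvalue on $P^p$ of
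\[
\sum_{1\leq j<N/2}\gamma_j\Omega_j,\qquad\gamma_j=\frac{2\,N!^2}{(2N+1)!}\binom{2j}{j}\binom{2j'}{j'}\big(H_{2j'}-H_{2j}\big).
\]
\end{proposition}

By Stirling's formula, there are absolute constants $c,C>0$ such that
\begin{equation}\label{gamma}
\gamma_1\geq c\,\frac{\log N}N,\qquad0<\gamma_j\leq C\,\frac{\log(N/j)}{N\sqrt j}.
\end{equation}

The first operator can be diagonalized at once. In terms of the spin vectors, one has $X_1=\frac12+2N^{-2}\,\mathbf J^{(1)}\cdot\mathbf J^{(2)}$. Up to a constant, the sum of the intermediate Casimir operators of all pairs is the total Casimir operator; see for example \cite{DGVV}. Hence
\begin{equation}\label{Casimir}
\Omega_1=\frac{p(d+1-p)}{N^2}\quad\text{on }P^p .
\end{equation}

\section{Lower bounds for the operators $\Omega_j$}
We shall show that the other terms in Proposition \ref{formula} cannot offset the first one. From now on, $\delta n\leq m\leq(1-\delta)n$, the integer $N$ is large, and $p\geq1$. Constants $c,C$ depend only on $\delta$, and constants $C_j$ only on $\delta$ and $j$.

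\subsection{Occupation numbers and matrix elements}
Let $n_a=\rho(|a\rangle\langle a|)$. Put $\tilde n_a=n_a-1$ for $a<m$ and $\tilde n_a=n_a$ for $a\geq m$, and let $\Delta_a=|a-m+\frac12|$. Counting the boxes of a Young diagram shows that on $A^p$ one has
\begin{equation}\label{boxes}
\sum_a\tilde n_a=0,\qquad\sum_a\Delta_a|\tilde n_a|=\sum_{b<a}n_a(1-n_b)=p .
\end{equation}
In particular, if $|g(a)-g(m)|\leq\eta\Delta_a$ for all $a$, then $|\sum_ag(a)\tilde n_a|\leq\eta p$.

Call $B$ a \emph{lowering shift} if there is a $k\geq1$ such that $B|a\rangle\in\mathbb R|a-k\rangle$ for all $a$. Such an operator satisfies $\rho(B)\psi_0=0$.

\begin{lemma}\label{normal}
Let $Y=Y_0+\sum_l\lambda_l(B_l\otimes B_l^*+B_l^*\otimes B_l)$, where $Y_0$ is diagonal and commutes with the flip, the $\lambda_l$ are real and the $B_l$ are lowering shifts. Then
\[
\rho_2(Y)=\sum_l\lambda_l\,\rho(B_l)^*\rho(B_l)+\sum_av(a)n_a-\sum_{b<a}\langle a,b|Y|a,b\rangle\,n_a(1-n_b),
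\]
where $v(a)=\sum_{b<a}\big(\langle a,b|Y|a,b\rangle-\langle b,a|Y|a,b\rangle\big)$ depends only on the restriction of $Y$ to $\Lambda^2V$.
\end{lemma}
\begin{proof}
One has $\rho_2(B\otimes B^*+B^*\otimes B)=\rho(B)^*\rho(B)-\rho(B^*B)$. The operator $\sum_l\lambda_lB_l^*B_l$ is diagonal with entries $\sum_{b<a}\langle b,a|Y|a,b\rangle$. Finally, $\rho_2(Y_0)=\sum_{b<a}\langle a,b|Y|a,b\rangle n_an_b$.
\end{proof}

Under the inclusion $\Sym^N\subset\Sym^j\otimes\Sym^{j'}$, one has
\[
|a\rangle=\sum_i\sqrt{w_a(i)}\;|i\rangle\otimes|a-i\rangle,\qquad w_a(i)=w_a^{N,j}(i)=\binom ji\binom{N-j}{a-i}\Big/\binom Na .
\]
It follows that
\begin{equation}\label{XA}
X_j=\sum_{i,i'=0}^jA_{i'i}\otimes A_{ii'},\qquad A_{i'i}|a\rangle=\sqrt{w_a(i)\,w_{a+i'-i}(i')}\;|a+i'-i\rangle .
\end{equation}
Put $K_j(a,b)=\langle a,b|X_j|a,b\rangle=\sum_iw_a(i)w_b(i)$. Schur's lemma gives
\begin{equation}\label{rows}
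\sum_bK_j(a,b)=\frac{N+1}{j+1}.
\end{equation}
The operator $X_j$ commutes with $x\otimes1+1\otimes x$. Take the matrix element of this relation between $\langle a,b|$ and $|a-1,b\rangle$, and sum over $b<l$. The sum telescopes to
\begin{equation}\label{Ward}
\sum_{b<l}\big(K_j(a-1,b)-K_j(a,b)\big)=\frac{u_l}{u_a}\,\langle a,l-1|X_j|a-1,l\rangle .
\end{equation}

The weights $w_a$ form a hypergeometric distribution, with variance
\[
\varsigma^2=j\,\frac aN\Big(1-\frac aN\Big)\frac{N-j}{N-1}.
\]

\begin{lemma}\label{local}
With absolute constants, one has
\[
w_a(i)\leq\frac C\varsigma,\qquad|w_a(i+1)-w_a(i)|\leq\frac C{\varsigma^2},\qquad\sum_iw_a(i)^2=\frac1{2\sqrt\pi\,\varsigma}+O(\varsigma^{-3}).
\]
\end{lemma}
\begin{proof}
A hypergeometric variable is a sum of independent Bernoulli variables \cite{VM}. Denote their variances by $v_l$. The characteristic function $\chi$ satisfies $|\chi(\theta)|^2=\prod_l(1-2v_l(1-\cos\theta))$. For $|\theta|\leq\pi$, this is at most $e^{-c\varsigma^2\theta^2}$, and it differs from $e^{-\varsigma^2\theta^2}$ by at most $C\varsigma^2\theta^4e^{-c\varsigma^2\theta^2}$. Fourier inversion and Parseval's identity give the three estimates.
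\end{proof}

\subsection{A bound that is uniform in $j$}
By \eqref{flip}, one may replace $-X_j$ with $X_{j'}$, for which the squares in Lemma \ref{normal} have positive coefficients. The last term in that lemma is then too large. We remove most of it by subtracting an operator which vanishes on $\Lambda^2V$ but is not $SU(2)$-invariant.

\begin{lemma}\label{uniform}
For $1\leq j<N/2$, one has $\Omega_j\geq-C(j^{-1}+N^{-1/2})\,p$ on $A^p$.
\end{lemma}
\begin{proof}
Split the $N$ factors of $V$ into three groups, of sizes $j$, $j$ and $N-2j$. Exchanging the last two groups gives
\[
X_{j'}=\sum_{s,s'=0}^{j'}B_{s's}\otimes B_{ss'},
\]
where $B_{s's}$ is the compression to $V$ of the operator $1\otimes|s'\rangle\langle s|$ on $\Sym^j\otimes\Sym^{j'}$.

Let $Z_f$ be the compression to $V\otimes V$ of the operator which exchanges the second groups and projects both third groups onto $|f\rangle\in\Sym^{N-2j}$. Composing with the flip only interchanges the roles of the first two groups. Hence $Z_fX_N=Z_f$, and $Z_f$ vanishes on $\Lambda^2V$. Explicitly,
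\[
Z_f=\sum_{s,s'}\varpi_s(f)\varpi_{s'}(f)\,B_{s's}\otimes B_{ss'},\qquad\varpi_s(f)=w_s^{j',j}(s-f).
\]

Let $F=[m-\sqrt N-2j,\,m+\sqrt N]$. If $j>\delta N/10$, put $\lambda=0$. Otherwise define $\lambda$ by
\[
\lambda^{-1}=\max\Big\{\sum_f\varpi_s(f)^2:\ |s-m|\leq\sqrt N+2j\Big\}.
\]
Set $z(s,s')=\lambda\sum_{f\in F}\varpi_s(f)\varpi_{s'}(f)$. As $\varpi_s$ is supported in $[s-j,s]$, one has $z(s,s)\leq1$ for all $s$. The Cauchy--Schwarz inequality then gives $z(s,s')\leq1$. The operator
\[
Y=X_{j'}-\lambda\sum_{f\in F}Z_f=\sum_{s,s'}\big(1-z(s,s')\big)B_{s's}\otimes B_{ss'}
\]
agrees with $-X_j$ on $\Lambda^2V$ and has nonnegative coefficients. Lemma \ref{normal} yields
\begin{equation}\label{sos}
\Omega_j\geq\sum_av(a)\tilde n_a-\sum_{b<a}D(a,b)\,n_a(1-n_b),
\end{equation}
where
\begin{align*}
v(a)&=\sum_{b<a}\big(K_{j'}(a,b)-K_j(a,b)\big),\\
D(a,b)&=\sum_s\big(1-z(s,s)\big)\,w_a(a-s)\,w_b(b-s).
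\end{align*}

Consider the first sum in \eqref{sos}. Apply \eqref{Ward} with $l=a$ to $j$ and to $j'$, and note that $K_j(a,a)=K_{j'}(a,a)$. This gives
\[
v(a)-v(a-1)=\sum_iw_{a-1}(i)\big(w_a(i+1)-w_a(i)\big).
\]
For $|a-m|\leq\delta N/2$, one has $\varsigma^2\geq cj$, so this difference is $O(1/j)$ by Lemma \ref{local}. Moreover $|v(a)|\leq CN/j$ for all $a$, by \eqref{rows}. Thus $|v(a)-v(m)|\leq C\Delta_a/j$, and the first sum is at least $-Cp/j$.

For the second sum, we claim that
\begin{equation}\label{D}
D(a,b)\leq C(j^{-1}+N^{-1/2})\qquad\text{if }|a-m|\leq\sqrt N .
\end{equation}
Here $\max_iw_a(i)\leq C/\sqrt j$, which suffices when $j>\delta N/10$. Let $j\leq\delta N/10$. For $|s-m|\leq\sqrt N+2j$, the variances of the $\varpi_s$ are comparable to $j$, and their ratios are $1+O(N^{-1/2}+j/N)$. If $w_a(a-s)\neq0$, then $\varpi_s$ is supported in $F$. The last estimate of Lemma \ref{local} then shows that
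\[
1-z(s,s)\leq C\big(j^{-1}+N^{-1/2}+j/N\big).
\]
Multiplying by $C/\sqrt j$ proves \eqref{D}.

By \eqref{boxes} and the symmetry of $D$, the pairs with an index within $\sqrt N$ of $m$ contribute at most $C(j^{-1}+N^{-1/2})p$. Any other pair $b<a$ with $n_a(1-n_b)\neq0$ contains an index $l$ with $\tilde n_l\neq0$ and $|l-m|>\sqrt N$. There are at most $Cp/\sqrt N$ such indices. For each of them, $\sum_bD(l,b)\leq\sum_bK_{j'}(l,b)\leq2$. This completes the proof.
\end{proof}

\subsection{Fixed $j$ and low codimension}
For bounded $j$, the constant in Lemma \ref{uniform} is not small enough. When $p$ is small compared with $N^2$, we use instead a truncated form of Kronig's identity from the bosonization of one-dimensional fermions \cite{Kr,ML}.

\begin{lemma}\label{low}
Fix $j$ and $0<\epsilon<\delta/4$. If $N$ is large enough and $p\leq\epsilon^4N^2$, then $\Omega_j\geq-C_j\,\epsilon\,p$ on $A^p$.
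\end{lemma}
\begin{proof}
Each $w_a(i)$ is a polynomial in $a/N$ of degree $j$ with bounded coefficients. Let $W=\{a:\Delta_a\leq\epsilon N\}$. For $a\in W$, one has
\[
w_a(i)=\beta_i+O_j(\Delta_a/N),\qquad\beta_i=\binom ji\Big(\frac mN\Big)^i\Big(1-\frac mN\Big)^{j-i},
\]
and the $\beta_i$ are bounded below. Put $\kappa_k=\sum_i\beta_i\beta_{i-k}$. This sequence is even and log-concave, so that $\kappa_k\leq\kappa_1$ for $k\geq1$. Put also $p_W=\sum_{a\in W}\Delta_a|\tilde n_a|\leq p$.

Formula \eqref{XA} gives
\[
\Omega_j=\mathcal D-\sum_{k\geq1}\sum_i\rho(A_{i-k,i})^*\rho(A_{i-k,i}).
\]
Here $\mathcal D$ is the diagonal operator, vanishing on $\psi_0$, given by
\begin{gather*}
\mathcal D=-\frac12\sum_i\rho(A_{ii})^2+\sum_ag(a)n_a+\mathrm{const},\\
g(a)=\frac12\sum_iw_a(i)^2+\sum_{k\geq1}\sum_iw_a(i)w_{a-k}(i-k).
\end{gather*}
The functions $g(a)$ and $w_a(i)$ have increments $O_j(1/N)$ in $a$. Using \eqref{boxes}, one obtains
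\[
\mathcal D=-\sum_a\Phi(a)\tilde n_a+O_j\Big(\frac pN+\frac{p^2}{N^2}\Big),\qquad\Phi(a)=\sum_{b<m}K_j(a,b).
\]
By \eqref{Ward} with $l=m$, the function $\Phi$ is nonincreasing, and $\Phi(a-1)-\Phi(a)=\kappa_1+O_j(\epsilon)$ on $W$. After subtracting $\frac12(\Phi(m-1)+\Phi(m))$ from $\Phi$, every term $-\Phi(a)\tilde n_a$ is nonnegative. Hence
\begin{equation}\label{diag}
\mathcal D\geq\kappa_1p_W-C_j\epsilon p .
\end{equation}

Now let $T_k=\sum|a-k\rangle\langle a|$, the sum being over those $a$ for which $a$ and $a-k$ lie in $W$. The operator $\sum_{k\in\mathbb Z}T_k\otimes T_{-k}$ vanishes on $\Lambda^2V$. Lemma \ref{normal} therefore gives
\begin{equation}\label{Kronig}
\sum_{k\geq1}\rho(T_k)^*\rho(T_k)=\sum_{\substack{a,b\in W\\ b<a}}n_a(1-n_b)=p_W-\frac12\Big(\sum_{a\in W}\tilde n_a\Big)^2\leq p_W .
\end{equation}
Write $A_{i-k,i}=\sqrt{\beta_i\beta_{i-k}}\,T_k+R$. The operator $R$ is a shift by $k\leq j$, whose weight at $a$ is $O_j(\Delta_a/(\epsilon N))$. In a basis vector of $\Lambda^mV$, an occupied index can move between $a$ and $a-k$ only if $\tilde n_a\neq0$, or $\tilde n_{a-k}\neq0$, or $m\leq a<m+k$. By \eqref{boxes}, the matrix of $\rho(R):A^p\to A^{p-k}$ thus has absolute row and column sums $O_j(p/(\epsilon N))$. Its norm is consequently at most $C_j\epsilon\sqrt p$. Together with \eqref{Kronig}, this shows that
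\[
\sum_{k\geq1}\sum_i\rho(A_{i-k,i})^*\rho(A_{i-k,i})\leq\sum_{k\geq1}\kappa_k\,\rho(T_k)^*\rho(T_k)+C_j\epsilon p\leq\kappa_1p_W+C_j\epsilon p .
\]
Subtracting this from \eqref{diag} gives the result.
\end{proof}

\subsection{Fixed $j$ and high codimension}
When $p$ is comparable to $N^2$, a mean-field estimate suffices. Let $de$ be the invariant probability measure on the sphere $\mathbb P^1(\mathbb C)$, whose points are represented by unit vectors $e$. We need the spherical form of the Riesz rearrangement inequality.

\begin{proposition}[\cite{BT}]\label{Riesz}
Let $k$ be a bounded nonincreasing function of the spherical distance. Among the subsets $E$ of the sphere of given measure, the integral $\int_E\int_Ek(e,e')\,de\,de'$ is largest for a spherical cap.
\end{proposition}

\begin{lemma}\label{high}
For fixed $j$, one has $\Omega_j\geq-o(N^2)$ on $\Lambda^mV$ as $N\to\infty$, uniformly in $m$.
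\end{lemma}
\begin{proof}
Let $F_l$ be an orthonormal basis of the hermitian operators on $\Sym^j$. Let $A(F)$ denote the compression of $F\otimes1$ to $V$, and put $y_l=\rho(A(F_l))/n$. Then
\[
2n^{-2}\rho_2(X_j)=\sum_ly_l^2+O_j(1/n).
\]
The $y_l$ are bounded and their commutators are $O_j(1/n)$. For each fixed integer $k$, it follows that
\[
\Big(\sum_ly_l^2\Big)^k=M_k\int_{|\xi|=1}(\xi\cdot y)^{2k}d\xi+O_{j,k}(1/n),\qquad M_k^{-1}=\int_{|\xi|=1}\xi_1^{2k}d\xi .
\]
Since $M_k^{1/k}\to1$ as $k\to\infty$, one obtains
\[
\Big\|\sum_ly_l^2\Big\|\leq\sup_{|\xi|=1}\|\xi\cdot y\|^2+o(1)=\sup_{\|\psi\|=1}\sum_l\langle\psi,y_l\psi\rangle^2+o(1).
\]

Let $\Pi(e)$ be the orthogonal projector on $e^{\otimes N}$. In operator norm, one has
\[
A(F)=n\int\langle e^{\otimes j},Fe^{\otimes j}\rangle\,\Pi(e)\,de+o(1).
\]
Indeed, for $F=|i'\rangle\langle i|$ both sides are shifts by $i'-i$. By \eqref{XA} and Euler's beta integral, their weights at $a=\nu N$ are both uniformly close to
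\[
\Big[\binom ji\binom j{i'}\nu^{i+i'}(1-\nu)^{2j-i-i'}\Big]^{1/2}.
\]
The function $f_\psi(e)=\langle\psi,\rho(\Pi(e))\psi\rangle$ satisfies $0\leq f_\psi\leq1$, because $\rho(\Pi(e))$ is a projector on $\Lambda^mV$. Its integral is $m/n$. We conclude that
\[
\sum_l\langle\psi,y_l\psi\rangle^2=\mathcal E(f_\psi)+o(1),\qquad\mathcal E(f)=\iint|\langle e,e'\rangle|^{2j}f(e)f(e')\,de\,de' .
\]

The functional $\mathcal E$ is convex and weakly continuous. Its maximum $\mathcal E_{\max}$ over such functions is attained at an indicator function, and hence at a cap by Proposition \ref{Riesz}. On the other hand, $f_{\psi_0}$ is a binomial distribution function. By the law of large numbers, it is within $o(1)$ in $L^1$ of the indicator of a cap of measure $m/n$. Therefore
\[
\Big\langle\psi_0,\sum_ly_l^2\,\psi_0\Big\rangle\geq\mathcal E_{\max}-o(1)\geq\Big\|\sum_ly_l^2\Big\|-o(1),
\]
which is the assertion.
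\end{proof}

\subsection{The ground state}
The three estimates can now be combined.

\begin{proposition}\label{gap}
For every $\delta\in(0,1/2]$ there are $c>0$ and $n_0$ such that, for $n\geq n_0$ and $\delta n\leq m\leq(1-\delta)n$,
\[
q_0(\alpha)-q_0(1)\geq c\,p\,\frac{\log n}n\qquad\text{for all }0\neq\alpha\in P^p .
\]
\end{proposition}
\begin{proof}
The case $p=0$ is trivial. Since $p\leq d/2$ and $d\geq\delta n^2/2$, formulas \eqref{gamma} and \eqref{Casimir} give $\gamma_1\Omega_1\geq c_1p\,N^{-1}\log N$ on $P^p$, with $c_1>0$ depending only on $\delta$.

By Lemma \ref{uniform} and \eqref{gamma}, one has
\[
\sum_{j_0<j<N/2}\gamma_j\Omega_j\geq-C\Big(\frac{\log N}{N\sqrt{j_0}}+\frac1N\Big)p .
\]
Fix $j_0$ so large that $C/\sqrt{j_0}\leq c_1/4$. For $2\leq j\leq j_0$, apply Lemma \ref{low} when $p\leq\epsilon^4N^2$ and Lemma \ref{high} otherwise. As $\epsilon$ is arbitrary, $\Omega_j\geq-o(1)\,p$ uniformly in $p$ and $m$. These finitely many terms contribute at least $-o(1)\,p\,N^{-1}\log N$. Proposition \ref{formula} now gives the result.
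\end{proof}

\begin{proof}[Proof of the Theorem]
Let $\phi$ be ample. Propositions \ref{reduction} and \ref{gap} show that $q_\phi(\alpha)>0$ for every nonzero primitive class $\alpha$. Lemma \ref{criterion} then gives (HL) and (HI). The number $n_0$ comes from Proposition \ref{gap}, so it depends neither on $K$ nor on the metric.
\end{proof}

\section{Conclusion}
The hard Lefschetz and Hodge index conjectures have been established in full for large Grassmannians $G(m,n)$ with $m/n$ bounded away from $0$ and $1$. Convexity reduced all ample metrics to one inequality for the invariant metric. That inequality was proved by showing that the multiplet of largest spin in $\Lambda^m\Sym^{n-1}\mathbb C^2$ is the ground state of an explicit two-body operator.

The reduction is valid for all $m$ and $n$. The conjectures for the remaining Grassmannians would therefore follow from the nonnegativity of the operator in Proposition \ref{formula}, and in particular from the inequalities $\Omega_j\geq0$ for $j<N/2$. These are not proved here.

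\end{document}
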